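\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,fullpage,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\tot}{\mathrm{tot}}
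\newcommand{\spin}{\mathrm{spin}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\bigO}{\mathrm{O}}

\begin{document}

\title{Spin parity and large genus asymptotics of sums of Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the sum of the Lyapunov exponents of the Hodge bundle distinguishes the connected components of every stratum of Abelian differentials. It is smallest on the odd component and largest on the hyperelliptic one. The gap between the even and the odd component is asymptotic to $\frac{\pi^2}{3}2^{-g}$, and we obtain its expansion to all orders, uniformly in the number and the orders of the zeros. This gives the sharp form of a comparison of Siegel--Veech constants expected by Chen--M\"oller--Sauvaget--Zagier.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Motivation and methods}
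This paper compares the dynamics of the Teichm\"uller flow on the different connected components of a stratum $\cH=\cH(m_1,\dots,m_n)$. Here $\cH$ is the moduli space of Abelian differentials of genus $g$ with labelled zeros of orders $m_i\ge1$. We set
\[
 k_i=m_i+1,\qquad \bk=(k_1,\dots,k_n),\qquad N=k_1+\dots+k_n=2g-2+n .
\]
The components were classified by Kontsevich--Zorich \cite{KZ03}. If $g\ge4$ and all $m_i$ are even, there are two non-hyperelliptic components $\cH^{\ev}$ and $\cH^{\od}$, which differ by the parity of the spin structure. In all other cases there is at most one non-hyperelliptic component. In addition, $\cH(2g-2)$ and $\cH(g-1,g-1)$ have a hyperelliptic component $\cH^{\hyp}$.

Each component $X$ has a Masur--Veech volume $\Vol(X)$, an area Siegel--Veech constant $c_{\area}(X)$, and non-negative Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_g$. By Eskin--Kontsevich--Zorich \cite[theorem~1]{EKZ14},
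\begin{equation}\label{eq:EKZ}
 \Lambda(X)\coloneqq\lambda_1+\dots+\lambda_g=\frac1{12}\sum_{i=1}^n\Bigl(k_i-\frac1{k_i}\Bigr)+\frac{\pi^2}{3}\,c_{\area}(X).
\end{equation}
In the low genus tables \cite{CM12,EKZ14} this sum depends on the component. For instance, it equals $13/7$, $2$ and $16/7$ on the odd, even and hyperelliptic components of $\cH(6)$. One is led to ask:
\begin{center}
\textsf{Do Lyapunov exponents detect the spin parity in every genus, and by how much?}
\end{center}

Eskin--Zorich \cite{EZ15} conjectured that $c_{\area}\to1/2$ on non-hyperelliptic components as $g\to\infty$, and that the two spin components have asymptotically equal volumes. They expected the difference of these volumes to be much smaller than the volumes themselves. The limits for entire strata were established in \cite{CMZ18,Sau18,Agg20,Agg19,CMSZ20}. Chen--M\"oller--Sauvaget--Zagier \cite[theorem~1.6]{CMSZ20} proved that the ratio of the volumes of the spin components is $1+\bigO(1/g)$, and they suggested that the same bound should hold for the Siegel--Veech constants. They also determined the asymptotics of the volume difference for a single zero \cite[proposition~11.1]{CMSZ20}. Sauvaget \cite{Sau21} expanded volumes in inverse powers of the genus when all zeros have large order, and indicated that his method applies to the other invariants as well.

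On the exact side, van Ittersum--Sauvaget \cite{vIS25} expressed the spin refinement of $c_{\area}$ through quasimodular forms, and Bud--Politopoulos--Velstra \cite{BPV26} gave closed formulae for a single zero. Chen \cite{Che26} recently estimated, component by component, the Siegel--Veech constants of Hurwitz spaces of minimal degree. For the spin components of a general stratum we know of no result on the sign or on the order of magnitude of $\Lambda(\cH^{\ev})-\Lambda(\cH^{\od})$. It turns out that no power of $1/g$ sees this difference.

We answer both parts of the question with three tools.
\begin{enumerate}
\item A \emph{tree polynomial} $Y_{\bk}$. Volumes and Siegel--Veech constants, with or without the spin sign, are values and first derivatives of this one polynomial. Tree expansions of cumulants of torus covers go back to Eskin--Okounkov \cite{EO01}.
\item A \emph{comparison theorem}. No coefficient of $Y_{\bk}$ decreases when two zeros are merged. This reduces our estimates to the case of a single zero.
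\item A \emph{large-order analysis}. In large genus one vertex of the tree carries almost all of the genus, and the rest of the tree produces the subleading corrections.
\end{enumerate}

\subsection*{Results}
The first theorem holds in every genus.

\begin{introtheorem}\label{thm:A}
Distinct connected components of a stratum of Abelian differentials have distinct sums of Lyapunov exponents. More precisely:
\begin{itemize}
\item if $g\ge4$ and all zeros have even order, then $\Lambda(\cH^{\od})<\Lambda(\cH^{\ev})$;
\item if $\cH$ has a hyperelliptic component, then $\Lambda(X)<\Lambda(\cH^{\hyp})$ for every other component $X$.
\end{itemize}
\end{introtheorem}

The new content is the first inequality. The second follows from the Weierstrass filtration of Yu--Zuo \cite{YZ12}, and we include the short argument.

The second theorem measures the gap. Write $n_r=\#\{i : k_i=r\}$.

\begin{introtheorem}\label{thm:B}
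Fix $K\ge0$. As $g\to\infty$, uniformly over all strata whose zeros have even order,
\begin{align}
 \Lambda(\cH^{\ev})-\Lambda(\cH^{\od})
 &=\frac{\pi^2}{3}\,2^{-g}\Bigl(1+\frac{\gamma_1}{N}+\dots+\frac{\gamma_K}{N^K}+\bigO(g^{-K-1})\Bigr),\label{eq:B1}\\
 \frac{\Vol(\cH^{\od})}{\Vol(\cH^{\ev})}-1
 &=2^{1-g}\Bigl(1+\frac{\delta_1}{N}+\dots+\frac{\delta_K}{N^K}+\bigO(g^{-K-1})\Bigr).\label{eq:B2}
\end{align}
The coefficients have the following properties.
\begin{itemize}
\item Both $\gamma_j$ and $\delta_j$ are computable polynomials in $n_3/N,n_5/N,\dots,n_{2j-1}/N$ with coefficients in $\Q[\pi^2]$.
\item The first two corrections do not depend on the stratum:
\[
 \gamma_1=\frac{\pi^2}{2}-3,\qquad \gamma_2=\frac{\pi^4}{8}-\pi^2-3,\qquad
 \delta_1=\frac{\pi^2}{2},\qquad \delta_2=\frac{\pi^4}{8}+\frac{\pi^2}{2}.
\]
\end{itemize}
In particular, $c_{\area}(\cH^{\ev})/c_{\area}(\cH^{\od})=1+2^{1-g}\bigl(1+\bigO(1/g)\bigr)$.
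\end{introtheorem}

Both theorems concern the sum of the exponents. Our method gives no information on individual exponents.

\section{The tree polynomial}\label{sec:trees}

This section is purely combinatorial. We define the polynomial $Y_{\bk}$, prove the comparison theorem, and deduce the behaviour of $Y_{\bk}$ in large genus. Throughout, $\bk$ is a tuple of odd positive integers, the entry $1$ is allowed unless stated otherwise, and $g$ is defined by $N=2g-2+n$. We write $N^{\underline m}=N(N-1)\cdots(N-m+1)$.

\subsection{Trees and their generating series}

\begin{definition}[Tree polynomial]\label{def:tree}
A \emph{tree of type $\bk$} is a finite bipartite tree with black vertices numbered $1,\dots,n$ and unnumbered white vertices. Each edge $e$ carries an odd positive label $\ell_e$, and $\sum_{e\ni i}(\ell_e+1)=k_i+1$ at each black vertex $i$. For a white vertex $w$ set
\[
 L_w=\sum_{e\ni w}\ell_e,\qquad g_w=1+\sum_{e\ni w}\frac{\ell_e-1}{2}.
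\]
We call $g_w$ the genus of $w$. For variables $c=(c_1,c_2,\dots)$ define
\[
 T_{\bk}(c)=\sum_{\Gamma\text{ of type }\bk}\frac1{|\Aut\Gamma|}\prod_{i=1}^n k_i^{\deg i-1}\prod_w L_w!\,c_{g_w},
 \qquad Y_{\bk}=\frac{T_{\bk}}{N!}.
\]
\end{definition}

A tree has one more vertex than it has edges. Hence
\begin{equation}\label{eq:count}
 \sum_w(L_w+1)=N+1,\qquad \sum_w g_w=g .
\end{equation}
For $n=1$ all white vertices are leaves, so that
\begin{equation}\label{eq:minimal}
 Y_{(2g-1)}=\sum_{W=1}^g\frac{(2g-1)^{W-1}}{W!\,(2g-1)!}
 \sum_{\substack{g_1+\dots+g_W=g\\ g_w\ge1}}\ \prod_{w=1}^W(2g_w-1)!\,c_{g_w}.
\end{equation}

For a Laurent series $f$ in $x^{-1}$, let $[f]_+$ be its polynomial part, let $[f]_-=f-[f]_+$, and let $\Res f$ be the coefficient of $x^{-1}$. A prime denotes $\partial_x$. Take variables $p_1,p_3,\dots$, give $p_\ell$ weight $\ell+1$, and define for all integers $a,b\ge1$
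\begin{equation}\label{eq:defs}
 P=\sum_{\ell\text{ odd}}p_\ell\,x^{-\ell-1},\qquad z=xe^{P},\qquad
 \Phi_a=[z^a]_+,\qquad H_a=\frac{\Res z^a}{a},\qquad G_{a,b}=\frac{\Res(\Phi_a'z^b)}{ab}.
\end{equation}
Both $H_a$ and $G_{a,b}$ are polynomials in the $p_\ell$ with non-negative coefficients, of weights $a+1$ and $a+b$ respectively. We have $H_a=0$ for even $a$. For odd $k$,
\begin{equation}\label{eq:Hk}
 H_k=\sum_{d\ge1}\frac{k^{d-1}}{d!}\sum_{\sum(\ell_i+1)=k+1}p_{\ell_1}\cdots p_{\ell_d},
 \qquad \Phi_k=\sum_{\ell\text{ odd}}\frac{\partial H_k}{\partial p_\ell}\,x^\ell .
\end{equation}

A \emph{planted} tree has one additional half-edge at a white vertex $w$. Its odd label $\ell$ counts towards $L_w$ and $g_w$, and $n=0$ is allowed. Let $p_\ell(t)$ be the sum over planted trees of all types of their weight times $t_{k_1}\cdots t_{k_n}/n!$, where $t=(t_1,t_3,\dots)$. This series has non-negative coefficients in $t$ and $c$, and $p_{2j-1}(0)=(2j-1)!\,c_j$.

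From now on we substitute $p_\ell=p_\ell(t)$ in \eqref{eq:defs}. We write $\partial_k=\partial/\partial t_k$, and $\partial_\nu=\prod_i\partial_{\nu_i}$ for a tuple $\nu$. Cutting a tree at its first black vertex and using \eqref{eq:Hk} gives
\begin{equation}\label{eq:TH}
 T_{(k,\nu)}=\partial_\nu H_k\big|_{t=0}.
\end{equation}
In the same way, the branches that can be attached to a white vertex by an edge of label $\ell$ are enumerated by the coefficient of $x^\ell$ in
\[
 s=\sum_{k\text{ odd}}t_k\Phi_k .
\]

\begin{lemma}\label{lem:fixed}
Let $P_0=P|_{t=0}$ and $E=\partial_1-\sum_l l\,t_l\partial_l$. Then
\begin{equation}\label{eq:fixed}
 P=[P_0(x-s)]_-,\qquad Ep_\ell=(\ell+1)p_\ell ,
\end{equation}
where $P_0(x-s)$ is defined by Taylor expansion in $s$.
\end{lemma}

\begin{proof}
Suppose that the planted vertex $w$ carries $r$ branches, and put $L=L_w$. Then $2g_w-1=L-r$, so the weight of $w$ is $L^{\underline r}p_{L-r}(0)=(-1)^r\Res(x^LP_0^{(r)})$. Summing over the branches gives $p_\ell=\Res\bigl(x^\ell P_0(x-s)\bigr)$ for odd $\ell$. Since $P_0(x-s)$ is even in $x$, the first identity follows.

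A black vertex with $k_i=1$ is a leaf whose edge has label $1$. Attaching it to a white vertex $w$ multiplies the weight by $L_w+1$. In a planted tree these factors add up to $\ell+1+N$, by \eqref{eq:count}. This is the second identity.
\end{proof}

\subsection{Merging two zeros}
Write $A\preceq B$ if the polynomial $B-A$ has non-negative coefficients. Set $T_{\bk}=0$ if an entry of $\bk$ is even.

\begin{theorem}[Comparison and recursion]\label{thm:merge}
Let $\bk=(a,b,\nu)$. Then $Y_{(a,b,\nu)}\preceq Y_{(a+b-1,\nu)}$. Consequently, for every $\bk$ of genus $g$,
\begin{equation}\label{eq:compare}
 0\preceq Y_{\bk}\preceq Y_{(2g-1)} .
\end{equation}
Moreover,
\begin{equation}\label{eq:Trec}
 \frac{T_{(a,b,\nu)}}{N}=\sum_{m\ge1}\frac{(-1)^{m-1}}{m}\sum\ \prod_{i=1}^mT_{(a_i+b_i-1,\,\nu^i)} .
\end{equation}
The inner sum runs over all decompositions $a=a_1+\dots+a_m$ and $b=b_1+\dots+b_m$ into positive integers, and all distributions of the labelled entries of $\nu$ among $m$ possibly empty tuples $\nu^1,\dots,\nu^m$.
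\end{theorem}

The recursion has alternating signs, so it does not by itself show the inequality. We derive both from the fact that $z$ solves the odd flows of the dispersionless KP hierarchy. The uniqueness argument below follows the pattern of \cite{TT95}, and the link between these flows and Grunsky coefficients is classical \cite{Teo03}. Put $\{f,h\}=f'\,\partial_1h-h'\,\partial_1f$.

\begin{proposition}[Dispersionless flows]\label{prop:flows}
For every odd $k$ we have $k\,\partial_kz=\{\Phi_k,z\}$.
\end{proposition}

\begin{proof}
Consider the derivation $D_k=k\partial_k-\{\Phi_k,\cdot\,\}$ and set $\Theta_k=z^{-1}D_kz$. Since $\{z^k,z\}=0$,
\[
 \Theta_k=k\,\partial_kP+z^{-1}\{z^k-\Phi_k,z\}
\]
contains only negative powers of $x$. On the other hand $\Theta_k=D_kP+x^{-1}\partial_1\Phi_k$, and the last term is polynomial in $x$ because $\Phi_k$ is odd. As $D_k$ preserves polynomials in $x$, the first identity in \eqref{eq:fixed} gives
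\begin{equation}\label{eq:Theta}
 \Theta_k=\bigl[P_0'(x-s)\,D_k(x-s)\bigr]_- .
\end{equation}
We have $D_kx=\partial_1\Phi_k$, $D_kt_l=k\delta_{k,l}-\delta_{l,1}\Phi_k'$ and $\Phi_1=x$. Therefore
\[
 D_k(x-s)=\partial_1\Phi_k-k\Phi_k+x\Phi_k'-\sum_lt_l\,D_k\Phi_l .
\]
Now $k\partial_k\Phi_l=[lz^l\Theta_k+\{\Phi_k,z^l\}]_+$, and likewise with $k$ and $l$ exchanged. Also
\[
 \{\Phi_k,z^l\}-\{\Phi_l,z^k\}-\{\Phi_k,\Phi_l\}=-\{z^k-\Phi_k,\,z^l-\Phi_l\}
\]
has no polynomial part. Hence $D_k\Phi_l=l\partial_l\Phi_k+[lz^l\Theta_k-kz^k\Theta_l]_+$.

The coefficient of $x^j$ in $\Phi_k$ has weight $k-j$, so the second identity in \eqref{eq:fixed} gives $E\Phi_k=k\Phi_k-x\Phi_k'$. We are left with
\[
 D_k(x-s)=-\sum_lt_l\,[lz^l\Theta_k-kz^k\Theta_l]_+ .
\]
By \eqref{eq:Theta}, if all $\Theta_k$ vanish to order $m\ge0$ in $t$, then they all vanish to order $m+1$. Thus they are zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:merge}]
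For odd $a$ and $b$, Proposition~\ref{prop:flows} and an integration by parts give
\[
 \partial_aH_b=\frac{\Res\{\Phi_a,z^b\}}{ab}=\partial_1G_{a,b}
 =\Bigl(a+b+\sum_ll\,t_l\partial_l\Bigr)G_{a,b},
\]
where the last step uses \eqref{eq:fixed}. Together with \eqref{eq:TH} this shows
\begin{equation}\label{eq:TG}
 T_{(a,b,\nu)}=N\,\partial_\nu G_{a,b}\big|_{t=0}.
\end{equation}
By Lagrange inversion, the inverse of $x\mapsto z$ is $\xi(z)=z-\sum_kH_kz^{-k}$. Its Faber polynomials are the $\Phi_a$, that is, $\log\frac{\xi(z)-x}{z}=-\sum_a\Phi_a(x)z^{-a}/a$ for independent variables $x$ and $z$. A change of variable in the residue defining $G_{a,b}$ gives $\Phi_a(\xi(y))=y^a-a\sum_bG_{a,b}\,y^{-b}$. Setting $x=\xi(y)$, we obtain the Grunsky identity
\begin{equation}\label{eq:Grunsky}
 \exp\Bigl(\sum_{a,b\ge1}G_{a,b}\,z^{-a}y^{-b}\Bigr)=\frac{\xi(z)-\xi(y)}{z-y}
 =1+\sum_{a,b\ge1}H_{a+b-1}\,z^{-a}y^{-b}.
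\end{equation}
All $G_{a,b}$, including those with even indices, have non-negative coefficients in $t$ and $c$. Expanding the exponential therefore gives $G_{a,b}\preceq H_{a+b-1}$. By \eqref{eq:TH} and \eqref{eq:TG}, this is the claimed inequality. Taking the logarithm of \eqref{eq:Grunsky} and applying $\partial_\nu$ at $t=0$ gives \eqref{eq:Trec}.
\end{proof}

\subsection{Large-order asymptotics of the tree polynomial}
In this subsection all $k_i\ge3$, so that $2g-1\le N\le3g-3$.

\begin{theorem}[Uniform expansion]\label{thm:expansion}
For $h\ge0$ and $2h\le m\le3h$ there are polynomials $\alpha_{h,m}$ of degree at most $h$ in $N,n_3,\dots,n_{2h-1}$, with coefficients in $\Q[c_1,\dots,c_h]$, with the following property. Let the $c_j$ be elements of norm at most $M$ in a commutative normed $\R$-algebra. Then for every $K\ge0$, as $g\to\infty$,
\begin{equation}\label{eq:expansion}
 Y_{\bk}(c)=\sum_{h=0}^Kc_{g-h}\,A_h+\bigO(g^{-K-1}),
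 \qquad A_h=\sum_{m=2h}^{3h}\frac{\alpha_{h,m}}{N^{\underline m}} .
\end{equation}
The implied constant depends only on $K$ and $M$. Furthermore $A_h=\bigO(N^{-h})$, and
\begin{equation}\label{eq:A012}
 A_0=1,\qquad A_1=\frac{c_1}{N-1},\qquad A_2=\frac{c_1^2}{2N^2}+\bigO(N^{-3}).
\end{equation}
\end{theorem}

The term $c_{g-h}A_h$ collects the trees that have a white vertex of genus $g-h$. The dominance of one large factor is a general feature of factorially divergent series; see \cite{Ben75} and the appendix of \cite{CMZ18}. The difficulty here is that $n$ may grow with $g$, and \eqref{eq:compare} removes it.

\begin{proof}
Let $g>2K$. By \eqref{eq:count}, a tree has at most one white vertex of genus at least $g-K$.

\smallskip\noindent\textsc{Trees with a large vertex.}
Root a tree at a white vertex $w$, and replace the factor $L_w!\,c_{g_w}$ by $x^{L_w}$. Let $B$ be the set of black vertices that are not adjacent to $w$. The total weight of the rooted trees is
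\begin{equation}\label{eq:minor}
 \sum_{B\subsetneq\{1,\dots,n\}}\Bigl(\prod_{i\in B}\partial_{k_i}\Bigr)\prod_{i\notin B}\Phi_{k_i}\Big|_{t=0}.
\end{equation}
Suppose that $B$ contains $b_r$ indices with $k_i=r$, and put $N_B=\sum_rrb_r$. There are $\prod_r\binom{n_r}{b_r}$ such sets, and for each of them
\[
 \prod_{i\notin B}\Phi_{k_i}=x^{N-N_B}\,e^{(N-N_B)P}\prod_r\Bigl(\frac{\Phi_r}{z^r}\Bigr)^{n_r-b_r}
 \eqqcolon\sum_{j\ge0}U_j\,x^{N-N_B-2j}.
\]
We have $P=\bigO(x^{-2})$ and $\Phi_r/z^r=1+\bigO(x^{-r-1})$. Hence $U_j$ has weight $2j$ in the $p_\ell$, and it is a polynomial of degree at most $j$ in $N,n_3,\dots,n_{2j-1}$.

In the term of \eqref{eq:minor} indexed by $B$ and $j$, the root has degree $n-|B|$ and $L_w=N-m$ with $m=N_B+2j$. Its genus is therefore $g-h$, where
\[
 h=j+\sum_{i\in B}\frac{k_i-1}{2}\ \ge\ j+|B|,\qquad m=2h+|B| .
\]
If $B\neq\emptyset$ then only $j\ge1$ contributes, so $k_i\le2h-1$ for all $i\in B$. For fixed $h$ there are finitely many choices of $j$ and $(b_r)$. Each gives a polynomial of degree at most $j+|B|\le h$ in $N,n_3,\dots,n_{2h-1}$. Restoring the factor $(N-m)!\,c_{g-h}$ and dividing by $N!$ gives $c_{g-h}A_h$ in the stated form. The degree bound gives $A_h=\bigO(N^{-h})$. For $B=\emptyset$ we have $U_0=1$, $U_1=Np_1$ and $U_2=N^2p_1^2/2+\bigO(N)$, which gives \eqref{eq:A012}.

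\smallskip\noindent\textsc{The remaining trees.}
We must bound the monomials of $Y_{\bk}$ in which all indices are smaller than $g-K$. By \eqref{eq:compare} we may assume that $\bk=(k)$ with $k=2g-1$, and use \eqref{eq:minimal}.

First, $\sum_{i+j=m+1}(2i-1)!\,(2j-1)!\le3(2m-1)!$, where $i,j\ge1$. Indeed, the extreme terms equal $(2m-1)!$ and each of the others is at most $6(2m-3)!$. By induction on $W$,
\begin{equation}\label{eq:conv}
 \sum_{g_1+\dots+g_W=g}\ \prod_w(2g_w-1)!\le3^{W-1}(2g-2W+1)! .
\end{equation}
Since $k^{\underline r}\ge(k/e)^r$ for $r\le k$, the monomials of degree $W$ contribute at most $M(3e^2M/k)^{W-1}$. The sum over $W\ge K+2$ is $\bigO(g^{-K-1})$.

Now let $2\le W\le K+1$, and let $g-h$ be the largest index, so that $K<h\le g-g/W$. Apply \eqref{eq:conv} to the other $W-1$ indices. The contribution is at most a constant times
\[
 \frac{k^{W-1}}{k!}\sum_{K<h\le g-g/W}(2g-2h-1)!\,(2h-2W+3)! .
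\]
The factorial is log-convex, so for large $g$ the largest summand is the one with $h=K+1$. There are at most $g$ summands. The expression is therefore $\bigO(g^{W-2K-2})=\bigO(g^{-K-1})$.
\end{proof}

\begin{remark}[Connection with resurgence]
For the values of $c$ used below, the Borel transform $\sum_jc_j\sigma^{2j-1}$ of the building block $P_0$ is meromorphic, with nearest poles at $\sigma=\pm1$. The polynomial \eqref{eq:minor} plays the role of the minor at these poles. Reading subleading corrections, and their polynomiality in the multiplicities, from such a minor is the technique used in \cite{EGGGL23} for $\psi$-class intersection numbers with fixed $n$.
\end{remark}

\section{Volumes and Siegel--Veech constants from trees}\label{sec:geometry}

We now identify two specialisations of $Y_{\bk}$ with geometric invariants, and we then account for the hyperelliptic components. Volumes are normalised as in \cite{CMSZ20}.

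It is convenient to work in $\R[\eps]/(\eps^2)$, with norm $|a+b\eps|=|a|+|b|$. For a component $X$ of $\cH$ put
\[
 v(X)=k_1\cdots k_n\Vol(X),\qquad C(X)=\frac{\pi^2}{3}c_{\area}(X),\qquad V(X)=v(X)\bigl(1+\eps\,C(X)\bigr).
\]
We extend $V$ additively to unions of components. By \eqref{eq:EKZ}, differences of $\Lambda$ within a stratum equal differences of $C$.

When all $k_i$ are odd, let $\cH^+$ and $\cH^-$ be the loci of even and odd parity. A hyperelliptic component, if present, lies in one of them. Define $v,C,v^\Delta,C^\Delta$ by
\[
 V(\cH)=v\,(1+\eps C),\qquad V(\cH^-)-V(\cH^+)=v^\Delta(1+\eps C^\Delta).
\]
Let $\eta(s)=(1-2^{1-s})\zeta(s)$, so that $\pi u/\sin\pi u=\sum_{j\ge0}2\eta(2j)u^{2j}$.

\begin{theorem}[Two specialisations]\label{thm:special}
Set
\[
 c_j^{\tot}=-2\eta(2j)-\eps\,\frac{\pi^2}{3}\eta(2j-2),\qquad
 c_j^{\spin}=2\zeta(2j)\,(1+\eps\,\delta_{j,1}).
\]
If all $k_i$ are odd, then
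\begin{equation}\label{eq:special}
 V(\cH)=-2\,Y_{\bk}(c^{\tot}),\qquad V(\cH^-)-V(\cH^+)=2^{1-g}\,Y_{\bk}(c^{\spin}).
\end{equation}
\end{theorem}

In particular $v^\Delta\ne0$, so $C^\Delta$ is well defined. It is the mean number of white vertices of genus one in a tree drawn with the weights $c_j=2\zeta(2j)$.

\begin{example}
We have $Y_{(3)}=c_2+c_1^2/4$. Both right-hand sides of \eqref{eq:special} equal $\frac{\pi^4}{40}(1+\frac{10}{9}\eps)$. This agrees with the facts that $\cH(2)$ is odd, has volume $\pi^4/120$, and has $\Lambda=4/3$.
\end{example}

\subsection{The entire stratum}
We use two known results. In both, an entry $k_i=1$ stands for a marked regular point. Write $V_g=v_g(1+\eps C_g)$ for $V(\cH(2g-2))$, where $g\ge1$.

The first is Sauvaget's formula \cite[theorem~1.6]{Sau18}, whose interpretation in terms of volumes and Siegel--Veech constants is unconditional by \cite[theorems~1.1 and~1.4]{CMSZ20}. After rescaling the variable by $2\pi$, its two identities are the two components of
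\begin{equation}\label{eq:Sauvaget}
 [u^{2g}]\,F^{2g}=-(2g)!\,c_g^{\tot}\quad(g\ge1),
 \qquad F=1+\frac12\sum_{j\ge1}(2j-1)!\,V_j\,u^{2j}.
\end{equation}

The second is the recursion of Chen--M\"oller--Sauvaget--Zagier. Put $\mathcal V_{\bk}=N!\,V(\cH)/2$, and $\mathcal V_{\bk}=0$ if the genus is not an integer. Then
\begin{equation}\label{eq:CMSZ}
 \frac{\mathcal V_{(a,b,\nu)}}{N}=\sum_{m\ge1}\frac1m\sum\ \prod_{i=1}^m\mathcal V_{(a_i+b_i-1,\,\nu^i)},
\end{equation}
with the same inner sum as in \eqref{eq:Trec}. The $\eps^0$ component is the volume recursion \cite[theorem~1.2]{CMSZ20}, written as in \cite[section~2]{Sau21}. The $\eps^1$ component is the corresponding recursion for area Siegel--Veech constants \cite[section~10]{CMSZ20}.

\begin{proof}[Proof of the first formula in \eqref{eq:special}]
Work at $t=0$. Integrating by parts and changing variable from $x$ to $z$ gives
\[
 (2g-1)!\,c_g=\Res(x^{2g-1}P)=-\frac1{2g}\Res\Bigl(x^{2g}\frac{z'}{z}\Bigr)
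 =-\frac1{2g}[u^{2g}]\Bigl(1-\sum_kH_ku^{k+1}\Bigr)^{2g}.
\]
These equations determine the $H_k=T_{(k)}$ successively. Comparison with \eqref{eq:Sauvaget} gives $\mathcal V_{\bk}=-T_{\bk}(c^{\tot})$ for $n=1$.

In \eqref{eq:CMSZ}, a factor with $a_i+b_i-1$ even vanishes, because all its other entries are odd. By \eqref{eq:Trec}, the quantities $-T_{\bk}$ satisfy the same recursion. The claim follows by induction on $n$.
\end{proof}

\subsection{The signed count}
For a function $f$ on strict partitions $\rho$, let
\[
 \langle f\rangle=\frac{\sum_\rho(-1)^{\mathrm{length}(\rho)}f(\rho)\,q^{|\rho|}}{\sum_\rho(-1)^{\mathrm{length}(\rho)}q^{|\rho|}},
\]
and let $\langle f_1|\cdots|f_n\rangle$ denote the associated cumulants. For odd $\ell\ge1$ put $\bp_\ell=\sum_i\rho_i^\ell-\zeta(-\ell)/2$, of weight $\ell+1$. Put also $\bp_{-1}=\sum_i\rho_i^{-1}$.

Consider connected covers of the square torus with $n$ fixed branch points, whose local monodromies are single cycles of lengths $k_1,\dots,k_n$. Each cover is counted with the inverse of the order of its automorphism group. Its \emph{Siegel--Veech weight} is the sum of the inverse cycle lengths of its horizontal monodromy. We use the following facts.
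\begin{enumerate}
\item[(i)] The number of covers of degree at most $d$ in $X=\cH^\pm$ is $(\Vol(X)+\mathrm o(1))\,d^{N+1}/(2N+2)$. For the weighted count, $\Vol(X)$ is replaced by $\Vol(X)C(X)$. See \cite{EO01}, \cite[proposition~17.1]{CMZ18} and \cite[section~2.5]{vIS25}.
\item[(ii)] Count covers by $q^{\mathrm{degree}}$, with sign $+$ for even and $-$ for odd parity. The generating series without and with the Siegel--Veech weight are
\[
 2^{1-g}\langle\mathbf f_{k_1}|\cdots|\mathbf f_{k_n}\rangle
 \qquad\text{and}\qquad
 2^{1-g}\langle\bp_{-1}|\mathbf f_{k_1}|\cdots|\mathbf f_{k_n}\rangle .
\]
The first formula is from \cite{EOP08} and the second from \cite[section~2]{vIS25}. The central character $\mathbf f_k$ is a polynomial in $\bp_1,\bp_3,\dots$ whose top weight part is $\mathbf h_k/k$, where $\mathbf h_k=-\frac12H_k|_{p_\ell=-2\bp_\ell}$. See \cite[theorem~6.7]{CMSZ20} and \cite[section~2.2]{vIS25}.
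\end{enumerate}

\begin{proof}[Proof of the second formula in \eqref{eq:special}]
Put $q=e^{-\tau}$ and let $\tau\to0^+$. Under the bracket, the events that different integers are parts of $\rho$ are independent. Hence, for odd $\ell_i\ge-1$ and up to an additive constant when $r=1$,
\[
 \langle\bp_{\ell_1}|\cdots|\bp_{\ell_r}\rangle=-\sum_{m,j\ge1}m^{\ell_1+\dots+\ell_r}j^{r-1}q^{mj}.
\]
For integers $a>b\ge0$ we have $\sum m^aj^bq^{mj}\sim a!\,\zeta(a-b+1)\tau^{-a-1}$. So for positive labels with sum $L$,
\begin{align}
 \langle\bp_{\ell_1}|\cdots|\bp_{\ell_r}\rangle&\sim-L!\,\zeta(L-r+2)\,\tau^{-L-1},\label{eq:white}\\
 \langle\bp_{-1}|\bp_{\ell_1}|\cdots|\bp_{\ell_r}\rangle&=\bigl(-\delta_{L,r}\,L!\,\zeta(2)+\mathrm o(1)\bigr)\tau^{-L-1}.\label{eq:white2}
\end{align}
In the second line the exponents of $m$ and $j$ are $L-1$ and $r$. The order of the pole is $L$ if $L\ge r+2$, and it is $r+1$ if $L=r$.

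A cumulant of $n$ monomials is a sum over the set partitions of their factors that connect all the monomials. Each partition contributes the product of the cumulants of its blocks. We regard it as a connected bipartite graph, with a black vertex for each monomial, a white vertex for each block, and an edge for each factor.

Suppose that the monomials have weights $k_i+1$, and that the graph has $W$ white vertices and $I$ edges. By \eqref{eq:white} its contribution has a pole of order
\[
 \sum_w(L_w+1)=N+n-I+W\le N+1,
\]
with equality exactly for trees. Monomials of lower weight give a pole of lower order. We may thus replace $k_i\mathbf f_{k_i}$ by $\mathbf h_{k_i}$, and keep only the trees of type $\bk$.

In the variables $-2\bp_\ell$, a white vertex $w$ of degree $r$ has leading coefficient $(-2)^{r-1}L_w!\cdot2\zeta(2g_w)$. In a tree the factors $(-2)^{r-1}$ multiply to $(-2)^{n-1}$. By \eqref{eq:Hk}, the black vertices supply $(-\frac12)^n$ and the remaining factors of Definition~\ref{def:tree}. Hence
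\[
 \tau^{N+1}\langle\mathbf h_{k_1}|\cdots|\mathbf h_{k_n}\rangle\longrightarrow-\tfrac12\,T_{\bk}\big|_{c_j=2\zeta(2j)} .
\]
An additional entry $\bp_{-1}$ must join one of the blocks. By \eqref{eq:white2} it leaves the leading term unchanged if the block has genus one, and it lowers the order of the pole otherwise. Its effect on the limit is therefore to apply $c_1\partial/\partial c_1$.

By (i), the generating series of $\cH^\pm$ multiplied by $\tau^{N+1}$ tends to $N!\Vol(\cH^\pm)/2$, and similarly with weights. Comparison with (ii) gives the formula.
\end{proof}

\subsection{The hyperelliptic components}
The following values are known \cite{AEZ16,EKZ14}.
\begin{center}
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{c|ccc}
\toprule
 & $\Vol$ & $\Lambda$ & $C$\\
\midrule
$\cH^{\hyp}(2g-2)$ & $\frac{2\pi^{2g}}{(2g+1)!}\frac{(2g-3)!!}{(2g-2)!!}$ & $\frac{g^2}{2g-1}$ & $\frac{g(2g+1)}{3(2g-1)}$\\
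$\cH^{\hyp}(g-1,g-1)$ & $\frac{8\pi^{2g}}{(2g+2)!}\frac{(2g-2)!!}{(2g-1)!!}$ & $\frac{g+1}{2}$ & $\frac{(g+1)(2g+1)}{6g}$\\
\bottomrule
\end{tabular}
\end{center}
When the zeros have even order, the parity of $\cH^{\hyp}$ is that of $\lfloor(g+1)/2\rfloor$ \cite{KZ03}.

Assume that $g\ge4$ and that all $k_i$ are odd. We use the subscripts $e,o,h$ for the components $\cH^{\ev},\cH^{\od},\cH^{\hyp}$, and set $v_h=0$ if the last one is absent. In both rows of the table, $v_hC_h$ equals $\pi^{2g}/(3(2g-1)!)$ times the ratio of double factorials. Hence
\begin{equation}\label{eq:hypsmall}
 v_h\le v_hC_h\le\theta_g\coloneqq\frac{\pi^{2g}}{6\,(2g-1)!}.
\end{equation}

\begin{lemma}[The gap]\label{lem:gap}
Let $\sigma=1$ if $\cH^{\hyp}$ is even and $\sigma=-1$ otherwise. Put $\bar C=(vC-v_hC_h)/(v-v_h)$. Then
\begin{equation}\label{eq:gap}
 \frac{2v_ev_o}{v_e+v_o}\bigl(\Lambda(\cH^{\ev})-\Lambda(\cH^{\od})\bigr)
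 =v^\Delta(\bar C-C^\Delta)-\sigma\,v_h(C_h-\bar C).
\end{equation}
\end{lemma}

\begin{proof}
Since $\bar C=(v_eC_e+v_oC_o)/(v_e+v_o)$, the left-hand side equals $(v_o-v_e)\bar C-(v_oC_o-v_eC_e)$. Now substitute $v_o-v_e=v^\Delta+\sigma v_h$ and $v_oC_o-v_eC_e=v^\Delta C^\Delta+\sigma v_hC_h$.
\end{proof}

\section{Large genus asymptotics of the spin gap}

In this section we insert the two specialisations into the uniform expansion. The outcome is that $C$ tends to $\pi^2/6$, while $C^\Delta$ tends to zero because white vertices of genus one become rare. The factor $2^{-g}$ comes from \eqref{eq:special}.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The sequences $c^{\tot}$ and $c^{\spin}$ are bounded. For fixed $h$,
\[
 c^{\tot}_{g-h}=-2\Bigl(1+\eps\frac{\pi^2}{6}\Bigr)+\bigO(4^{-g}),\qquad c^{\spin}_{g-h}=2+\bigO(4^{-g}).
\]
Theorems~\ref{thm:expansion} and~\ref{thm:special} give, uniformly in the stratum,
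\begin{equation}\label{eq:four}
\begin{aligned}
 \tfrac14\,v\,(1+\eps C)&=\Bigl(1+\eps\frac{\pi^2}{6}\Bigr)\sum_{h=0}^KA_h(c^{\tot})+\bigO(g^{-K-1}),\\
 2^{g-2}\,v^\Delta(1+\eps C^\Delta)&=\sum_{h=0}^KA_h(c^{\spin})+\bigO(g^{-K-1}).
\end{aligned}
\end{equation}
The bound $\theta_g$ decays faster than any exponential. So $v_e$ and $v_o$ both equal $v/2+\bigO(2^{-g})$, and Lemma~\ref{lem:gap} yields
\begin{equation}\label{eq:gapasy}
 \Lambda(\cH^{\ev})-\Lambda(\cH^{\od})=\frac{2v^\Delta}{v}(C-C^\Delta)+\bigO(4^{-g}),
 \qquad \frac{v_o}{v_e}-1=\frac{2v^\Delta}{v}+\bigO(4^{-g}).
\end{equation}

Write each $n_r$ as $N$ times the ratio $n_r/N\in[0,1]$. Then $A_h$ has a uniform expansion in the powers $N^{-j}$ with $j\ge h$, whose coefficients are polynomials in $n_3/N,\dots,n_{2h-1}/N$ and $c_1,\dots,c_h$. Both components of each $c_j^{\tot}$ and $c_j^{\spin}$ lie in $\pi^2\Q[\pi^2]$. In particular the expansion of $C-C^\Delta$ is divisible by $\pi^2$. Substituting \eqref{eq:four} into \eqref{eq:gapasy} gives expansions of the form \eqref{eq:B1} and \eqref{eq:B2}.

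It remains to compute the first terms. By \eqref{eq:A012}, $A_0+A_1+A_2=\exp\bigl(c_1/(N-1)\bigr)+\bigO(g^{-3})$. Also $c_1^{\tot}=-\frac{\pi^2}{6}(1+\eps)$ and $c_1^{\spin}=\frac{\pi^2}{3}(1+\eps)$. Thus, up to errors $\bigO(g^{-3})$,
\[
 2^g\,\frac{v^\Delta}{v}=\exp\Bigl(\frac{\pi^2}{2(N-1)}\Bigr),\qquad
 C=\frac{\pi^2}{6}\Bigl(1-\frac1{N-1}\Bigr),\qquad
 C^\Delta=\frac{\pi^2}{3(N-1)} .
\]
It follows that
\[
 \Lambda(\cH^{\ev})-\Lambda(\cH^{\od})
 =\frac{\pi^2}{3}\,2^{-g}\Bigl(1-\frac3{N-1}\Bigr)\exp\Bigl(\frac{\pi^2}{2(N-1)}\Bigr)\bigl(1+\bigO(g^{-3})\bigr).
\]
Expanding in $1/N$ gives $\gamma_1,\gamma_2,\delta_1,\delta_2$. Finally $C_o=\pi^2/6+\bigO(1/g)$, which gives the statement on the ratio of Siegel--Veech constants.
\end{proof}

\section{Ordering of the components in every genus}

We now prove Theorem~\ref{thm:A}. The hyperelliptic inequality comes first, because it controls the last term of \eqref{eq:gap}.

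\subsection{The hyperelliptic inequality}
The following argument is that of Yu--Zuo \cite{YZ12}.

\begin{lemma}\label{lem:hyp}
Let $X$ be a non-hyperelliptic component of $\cH(2g-2)$ or $\cH(g-1,g-1)$. Then $\Lambda(X)\le\Lambda(\cH^{\hyp})-1/k_1$.
\end{lemma}

\begin{proof}
The number $\Lambda(X)$ is a limit of averages of the sums of exponents of arithmetic Teichm\"uller curves in $X$ \cite[appendix~A]{Che11}. It suffices to bound the sum $\Lambda$ for one such curve.

After a finite base change, let $f$ be the corresponding semistable family, $\omega$ its relative dualising sheaf, and $\mathcal L\subset f_*\omega$ the tautological line bundle. Then $\Lambda=\deg f_*\omega/\deg\mathcal L$. The zeros give disjoint sections $Z_i$, whose cotangent lines have degree $\deg\mathcal L/k_1$ \cite[section~4]{CM12}.

For $0\le r\le2g-1$ let $\Delta_r=rZ_1$ in the first stratum, and $\Delta_r=\lceil r/2\rceil Z_1+\lfloor r/2\rfloor Z_2$ in the second. Put $j_r=r$ and $j_r=\lceil r/2\rceil$ respectively. The quotient $f_*\omega(-\Delta_{r-1})/f_*\omega(-\Delta_r)$ embeds in the $j_r$-th power of a cotangent line. It is non-zero for exactly $g$ values $r_1<\dots<r_g$. Hence $\Lambda\le\sum_ij_{r_i}/k_1$.

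Clifford's theorem gives $r_i\le2i-1$. Outside the hyperelliptic component $\Delta_2$ is not a $g^1_2$ on the fibres, so $r_2=2$. Since $j_2=j_3-1$ and $\sum_ij_{2i-1}/k_1=\Lambda(\cH^{\hyp})$, the lemma follows.
\end{proof}

\subsection{The spin inequality}
By Lemma~\ref{lem:gap} we need a lower bound for $C$ and an upper bound for $C^\Delta$. The positive recursion \eqref{eq:CMSZ} reduces the first to a single zero, and the comparison theorem does the same for the second.

\begin{proposition}[Effective bounds]\label{prop:bounds}
Suppose that $g\ge5$ and that all zeros have even order. Then $v>2$ and $v^\Delta>2^{2-g}$. Moreover,
\[
 C\ge\begin{cases}1&\text{if }g=5,6,\\ 3/4&\text{if }g\ge7,\end{cases}
 \qquad\qquad
 C^\Delta<\begin{cases}0.93&\text{if }g=5,\\ 0.72&\text{if }g\ge6.\end{cases}
\]
\end{proposition}

\begin{proof}
Iterating \eqref{eq:CMSZ} expresses $V(\cH)$ as $V_g$ plus a combination, with non-negative coefficients, of non-empty products of $V_1,\dots,V_{g-1}$. Hence $v\ge v_g$, and $C$ is a weighted average of non-empty sums of the numbers $C_j$ with $j\le g$. The bounds on $v$ and $C$ now follow from Lemma~\ref{lem:total}.

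The polynomial $Y_{\bk}$ has non-negative coefficients. It contains the term $c_g$, from the tree with one white vertex. It also contains $c_1c_{g-1}/(N-1)$, from the $n$ trees with one additional white leaf of genus one. Therefore
\[
 v^\Delta>2^{2-g}\Bigl(1+\frac{\pi^2}{3(N-1)}\Bigr).
\]
Next, $v^\Delta C^\Delta$ is the value of $2^{1-g}c_1\,\partial Y_{\bk}/\partial c_1$ at $c_j=2\zeta(2j)$. By \eqref{eq:compare} it is at most the corresponding value for $Y_{(2g-1)}$. In a monomial of degree $W<g$ the exponent of $c_1$ is at most $W-1$. Hence $v^\Delta C^\Delta\le2^{2-g}Q_g$, with $Q_g$ as in \eqref{eq:RQ}.

For $g\ge6$, Lemma~\ref{lem:numerical} gives $C^\Delta<Q_g<0.72$. For $g=5$ we have $N\le12$, so $C^\Delta<1.19/(1+\pi^2/33)<0.93$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The second inequality is Lemma~\ref{lem:hyp}. By the classification of components, it remains to prove the first.

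Let $g\ge5$. We show that the right-hand side of \eqref{eq:gap} is positive. Lemma~\ref{lem:hyp}, the bound \eqref{eq:hypsmall} and the inequality $v>2$ give
\[
 0\le v_h(C_h-\bar C)\le\theta_g,\qquad \bar C\ge C-\theta_g/2 .
\]
We have $\theta_5<0.044$ and $\theta_6<0.004$. For $g\ge7$ we have $2^{g-2}\theta_g<0.008$, since this holds for $g=7$ and the sequence decreases from there. Now apply Proposition~\ref{prop:bounds}.
\begin{itemize}
\item If $g=5$, then $\sigma=-1$ and $\bar C>0.97>C^\Delta$.
\item If $g=6$, then $v^\Delta(\bar C-C^\Delta)>0.27/16>\theta_6$.
\item If $g\ge7$, then $v^\Delta(\bar C-C^\Delta)>0.02\cdot2^{2-g}>\theta_g$.
\end{itemize}

For $g=4$ there are three strata, whose exponent sums are known \cite{CM12,EKZ14}. Table~\ref{tab:four} lists them, together with the polynomials from which Theorem~\ref{thm:special} recovers them. The inequality holds in each case.
\end{proof}

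\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|l|cc}
\toprule
Stratum & $7!\,Y_{\bk}$ & $\Lambda(\cH^{\od})$ & $\Lambda(\cH^{\ev})$\\
\midrule
$\cH(6)$ & $p_7+7p_1p_5+\frac72p_3^2+\frac{49}{2}p_1^2p_3+\frac{343}{24}p_1^4$ & $13/7$ & $2$\\
$\cH(4,2)$ & $p_7+6p_1p_5+\frac52p_3^2+\frac{35}{2}p_1^2p_3+\frac{75}{8}p_1^4$ & $29/15$ & $32/15$\\
$\cH(2,2,2)$ & $p_7+\frac{21}{4}p_1p_5+2p_3^2+\frac{27}{2}p_1^2p_3+\frac{27}{4}p_1^4$ & $2$ & $737/333$\\
\bottomrule
\end{tabular}
\medskip
\caption{Genus four. Here $p_{2j-1}=(2j-1)!\,c_j$.}
\label{tab:four}
\end{table}

\appendix
\section{Estimates for a single zero}

Put $\beta_j=(2j-1)!\,\zeta(2j)$ and
\[
 S_{g,W}=\sum_{\substack{g_1+\dots+g_W=g\\ g_w\ge1}}\beta_{g_1}\cdots\beta_{g_W},
 \qquad y_{g,W}=\frac{(4g-2)^{W-1}}{W!\,(2g-1)!}\,S_{g,W}.
\]
Thus $2y_{g,W}$ is the term of degree $W$ in \eqref{eq:minimal}, evaluated at $c_j=2\zeta(2j)$. Set
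\begin{equation}\label{eq:RQ}
 R_g=\sum_{W=2}^gy_{g,W},\qquad Q_g=y_{g,g}+\sum_{W=2}^g(W-1)\,y_{g,W}.
\end{equation}

\begin{lemma}\label{lem:numerical}
We have $Q_5<1.19$. For all $g\ge6$ we have $R_g<0.499$ and $Q_g<0.72$.
\end{lemma}

\begin{proof}
Direct evaluation gives the following values of $y_{g,W}$, rounded up.
\begin{center}
\begin{tabular}{c|ccccc}
\toprule
$W$ & 2&3&4&5&6\\
\midrule
$g=5$ & 0.4523&0.1785&0.0775&0.0291&\\
$g=6$ & 0.3516&0.0994&0.0318&0.0117&0.0036\\
\bottomrule
\end{tabular}
\end{center}
This proves the bounds for $g=5,6$. We show that $R_g$ and $Q_g$ decrease for $g\ge6$.

Let $W\le g$ and $m=g+1-W$. For a composition of $g+1$ into $W$ parts we have $\sum_w(g_w-1)=m$. Lowering one part by $1$, and using $\beta_{j+1}\le2j(2j+1)\beta_j$, we get
\[
 m\,S_{g+1,W}=\sum_{g_1+\dots+g_W=g}\beta_{g_1}\cdots\beta_{g_W}\sum_wg_w\frac{\beta_{g_w+1}}{\beta_{g_w}}
 \le S_{g,W}\,\max\sum_w2g_w^2(2g_w+1).
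\]
By convexity the maximum is attained at $(m,1,\dots,1)$. Hence
\begin{equation}\label{eq:ratio}
 \frac{y_{g+1,W}}{y_{g,W}}\le\Bigl(\frac{2g+1}{2g-1}\Bigr)^{g-m}\,\frac{2m(2m+1)+6(g-m)/m}{2g(2g+1)} .
\end{equation}
The first factor is at most $\prod_{j=m+1}^g\frac{2j+1}{2j-1}=\frac{2g+1}{2m+1}$. So the ratio is at most
\[
 \frac mg+\frac{g-m}{g}\cdot\frac{3}{m(2m+1)}\le1 .
\]
It remains to absorb the new term $y_{g+1,g+1}$. We have $(\frac{2g+1}{2g-1})^{g-1}<e$. For $g\ge6$, the case $m=1$ of \eqref{eq:ratio} and the definition of $y_{g,g}$ give
\[
 \frac{y_{g+1,g}}{y_{g,g}}\le\frac{3e}{2g+1}<0.63,\qquad
 \frac{y_{g+1,g+1}}{y_{g,g}}\le\frac{e\,\zeta(2)}{g(g+1)}<0.11 .
\]
Since $0.63+0.11<1$ and $0.63(g-1)+0.11(g+1)<g$, we conclude that $R_{g+1}<R_g$ and $Q_{g+1}<Q_g$.
\end{proof}

\begin{lemma}\label{lem:total}
For all $g\ge1$ we have $2<v_g<4$ and $C_g\ge3/4$. For $g\le6$ we have $C_g\ge1$.
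\end{lemma}

\begin{proof}
Write $F=F_0+\eps F_1$ in \eqref{eq:Sauvaget}. The series $F_0$ has non-negative coefficients. Keeping only the term of $[u^{2g}]F_0^{2g}$ that involves $v_g$ gives $v_g\le4\eta(2g)<4$.

By \eqref{eq:minimal} and \eqref{eq:special}, and since $\eta(2j)<\zeta(2j)$, we have $v_g\ge4(\eta(2g)-R_g)$. For $g\ge6$ this exceeds $4(1-2^{-12}-0.499)>2$. The same formulae give
\[
 v_1=3.28\ldots,\quad v_2=2.43\ldots,\quad v_3=2.69\ldots,\quad v_4=2.98\ldots,\quad v_5=3.20\ldots .
\]

The $\eps^1$ component of \eqref{eq:Sauvaget} reads
\[
 [u^{2g}]\bigl(F_1F_0^{2g-1}\bigr)=\frac{\pi^2}{6}(2g-1)\,[u^{2g-2}]F_0^{2g-2}\qquad(g\ge1),
\]
and these equations determine $F_1$. With primes now denoting $d/du$, their solution is
\[
 F_1=\frac{\pi^2}{6}\,u^2\Bigl(\frac{u}{F_0-uF_0'}\Bigr)' .
\]
Indeed, since $(F_0/u)'=-(F_0-uF_0')/u^2$, an integration by parts gives
\[
 [u^{-1}]\Bigl(\frac{u}{F_0-uF_0'}\Bigr)'\Bigl(\frac{F_0}{u}\Bigr)^{2g-1}
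 =(2g-1)\,[u^{0}]\Bigl(\frac{F_0}{u}\Bigr)^{2g-2}.
\]
Now $F_0-uF_0'=1-\frac12\sum_j(2j-1)\,(2j-1)!\,v_ju^{2j}$. Expand its inverse as a geometric series, all of whose terms have non-negative coefficients. This gives $C_1=1$, and the linear term gives
\[
 C_g\ge\frac{\pi^2}{6}\cdot\frac{2g-3}{2g-2}\cdot\frac{v_{g-1}}{v_g}\qquad(g\ge2).
\]
For $2\le g\le6$ the right-hand side exceeds $1$, by the values above and $v_6<4$. For $g\ge7$ it exceeds $\frac{\pi^2}{6}\cdot\frac{11}{12}\cdot\frac12>\frac34$.
\end{proof}

\begin{thebibliography}{EGGGL23}

\bibitem[Agg19]{Agg19} A.~Aggarwal, \emph{Large genus asymptotics for Siegel--Veech constants}, Geom. Funct. Anal. 29 (2019).

\bibitem[Agg20]{Agg20} A.~Aggarwal, \emph{Large genus asymptotics for volumes of strata of Abelian differentials}, with an appendix by A.~Zorich, J. Amer. Math. Soc. 33 (2020).

\bibitem[AEZ16]{AEZ16} J.~Athreya, A.~Eskin, A.~Zorich, \emph{Right-angled billiards and volumes of moduli spaces of quadratic differentials on $\mathbb{CP}^1$}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

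\bibitem[Ben75]{Ben75} E.~A.~Bender, \emph{An asymptotic expansion for the coefficients of some formal power series}, J. London Math. Soc. 9 (1975).

\bibitem[BPV26]{BPV26} A.~Bud, G.~Politopoulos, S.~Velstra, \emph{Spin volumes of minimal strata and Chiodo integrals}, arXiv:2608.23334.

\bibitem[Che11]{Che11} D.~Chen, \emph{Square-tiled surfaces and rigid curves on moduli spaces}, Adv. Math. 228 (2011).

\bibitem[Che26]{Che26} D.~Chen, \emph{Nonvarying and varying strata of Abelian differentials}, arXiv:2612.17279.

\bibitem[CM12]{CM12} D.~Chen, M.~M\"oller, \emph{Nonvarying sums of Lyapunov exponents of Abelian differentials in low genus}, Geom. Topol. 16 (2012).

\bibitem[CMSZ20]{CMSZ20} D.~Chen, M.~M\"oller, A.~Sauvaget, D.~Zagier, \emph{Masur--Veech volumes and intersection theory on moduli spaces of Abelian differentials}, Invent. Math. 222 (2020).

\bibitem[CMZ18]{CMZ18} D.~Chen, M.~M\"oller, D.~Zagier, \emph{Quasimodularity and large genus limits of Siegel--Veech constants}, J. Amer. Math. Soc. 31 (2018).

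\bibitem[EKZ14]{EKZ14} A.~Eskin, M.~Kontsevich, A.~Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES 120 (2014).

\bibitem[EO01]{EO01} A.~Eskin, A.~Okounkov, \emph{Asymptotics of numbers of branched coverings of a torus and volumes of moduli spaces of holomorphic differentials}, Invent. Math. 145 (2001).

\bibitem[EOP08]{EOP08} A.~Eskin, A.~Okounkov, R.~Pandharipande, \emph{The theta characteristic of a branched covering}, Adv. Math. 217 (2008).

\bibitem[EZ15]{EZ15} A.~Eskin, A.~Zorich, \emph{Volumes of strata of Abelian differentials and Siegel--Veech constants in large genera}, Arnold Math. J. 1 (2015).

\bibitem[EGGGL23]{EGGGL23} B.~Eynard, E.~Garcia-Failde, A.~Giacchetto, P.~Gregori, D.~Lewa\'nski, \emph{Resurgent large genus asymptotics of intersection numbers}, arXiv:2309.03143.

\bibitem[vIS25]{vIS25} J.-W.~van Ittersum, A.~Sauvaget, \emph{Cylinder counts and spin refinement of area Siegel--Veech constants}, Comment. Math. Helv. 100 (2025).

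\bibitem[KZ03]{KZ03} M.~Kontsevich, A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003).

\bibitem[Sau18]{Sau18} A.~Sauvaget, \emph{Volumes and Siegel--Veech constants of $\mathcal H(2g-2)$ and Hodge integrals}, Geom. Funct. Anal. 28 (2018).

\bibitem[Sau21]{Sau21} A.~Sauvaget, \emph{The large genus asymptotic expansion of Masur--Veech volumes}, Int. Math. Res. Not. (2021).

\bibitem[TT95]{TT95} K.~Takasaki, T.~Takebe, \emph{Integrable hierarchies and dispersionless limit}, Rev. Math. Phys. 7 (1995).

\bibitem[Teo03]{Teo03} L.-P.~Teo, \emph{Analytic functions and integrable hierarchies: characterization of tau functions}, Lett. Math. Phys. 64 (2003).

\bibitem[YZ12]{YZ12} F.~Yu, K.~Zuo, \emph{Weierstrass filtration on Teichm\"uller curves and Lyapunov exponents: upper bounds}, arXiv:1209.2733.

\end{thebibliography}

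\end{document}
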